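\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\V}{\mathcal V}
\newcommand{\X}{\mathsf X}
\newcommand{\Y}{\mathsf Y}
\newcommand{\e}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\bk}{\mathrm{bulk}}
\newcommand{\full}{\mathrm{full}}
\newcommand{\exc}{\mathrm{exc}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\off}{off}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[A dichotomy for half-space polymers]{Pinning or polynomially subdiffusive fluctuations:\\ a dichotomy for half-space directed polymer models}
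\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Ginsburg proved that if an attractive wall raises the limiting free energy of a half-space directed polymer, then the polymer is pinned and its free energy has diffusive Gaussian fluctuations. He conjectured the converse. We prove this conjecture at positive and zero temperature, and show that a polynomial gap separates the two phases. For general weights with an exponential moment, the variance of the free energy is $\varsigma^2n+O(1)$ with $\varsigma>0$ when the wall raises the limiting free energy. In every other case, including at the critical point, it is $O(n^{1-\e})$ for a universal $\e>0$. The main step concerns the full space. We show that planar directed polymers and last passage percolation with general i.i.d.\ weights stay within $n^{1/2-\e}$ of their limit shape, with no assumption on that shape. Outside the integrable models, earlier bounds improved on the diffusive scale only by logarithmic factors.
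\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction, main results, and proof ideas}

A directed polymer next to an attractive wall can either collect the rewards on the wall or search the bulk for favorable disorder. Kardar \cite{Kar85} predicted that this competition produces a depinning transition. The transition is well understood in integrable models: see \cite{BR01,BBCS18} for last passage percolation (LPP), and \cite{BW23,IMS22,BCD23,DZ24} for the log-Gamma polymer. In those models the free energy has variance of order $n$ in the bound phase and fluctuations of order $n^{1/3}$ otherwise.

For general weights, Ginsburg \cite{Gin23} found a sufficient condition for the bound phase, which he called \emph{law of large numbers (LLN) separation}: the wall strictly increases the limiting free energy. He showed that it implies pinning, variance of order $n$, and a central limit theorem \cite[Theorems 1.4 and 1.7]{Gin23}, and conjectured that it is also necessary \cite[Remark 1.9]{Gin23}. He observed that necessity would follow if the free energy without the attraction were within $o(\sqrt n)$ of its linear growth.

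Estimates of that kind go back to Benjamini--Kalai--Schramm \cite{BKS03}, who improved Kesten's $O(n)$ variance bound for first passage percolation \cite{Kes93} to $O(n/\log n)$. See \cite{BR08,DHS15} for wider classes of weights and \cite{Gra12} for LPP. For full-space polymers with nearly gamma weights, Alexander--Zygouras \cite{AZ13} proved concentration at scale $\sqrt{n/\log n}$, and showed that the mean is within $O(\sqrt{n/\log n}\,\log\log n)$ of its linear growth. A polynomial improvement was recently obtained for rotationally invariant first passage percolation, by Basu--Sidoravicius--Sly \cite{BSS26} and then by Armstrong--Bou-Rabee \cite{AB26}. In that setting the limit shape is a Euclidean ball. To our knowledge, no polynomial improvement was known for lattice polymers or LPP with general weights, where the shape may have corners or flat pieces.

We prove such an improvement for planar directed models, and use it to settle Ginsburg's conjecture.

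\subsection{Model}
We work on the lattice $\{(x,t)\in\Z^2:x+t\text{ even}\}$, with the wall $\V=\{x=0\}$. Fix real random variables $\X,\Y$ such that
\begin{enumerate}[label=(\alph*)]
\item $\E e^{c|\X|}+\E e^{c|\Y|}<\infty$ for some $c>0$, and
\item $\X$ is not almost surely constant.
\end{enumerate}
The weights $\omega(x,t)$, $x\ge0$, are independent, with the law of $\Y$ on $\V$ and that of $\X$ elsewhere. Paths take steps $(\pm1,1)$. The energy $H(\pi)$ is the sum of the weights on $\pi$, omitting its first site. (That site is included in \cite{Gin23}, which affects none of the results below.) For a set $\Pi$ of paths, put
\[
F(\Pi)=\log\sum_{\pi\in\Pi}e^{H(\pi)},\qquad L(\Pi)=\max_{\pi\in\Pi}H(\pi).
\]
The letter $G$ stands for either $F$ or $L$, and we call it the free energy.

For even $n$, let $G_n$ be the free energy of the paths $(0,0)\to(0,n)$ in $\{x\ge0\}$. If $G=F$, let $\Q$ be the probability measure on these paths proportional to $e^{H(\pi)}$. If $G=L$, let $\Q$ be the point mass at the leftmost maximizer. By superadditivity,
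\[
g:=\lim_n \E G_n/n=\sup_n\E G_n/n .
\]
Let $g^\bk$ be the value of $g$ when $\Y$ is replaced by $\X$. Always $g\ge g^\bk$, by \eqref{eq:exc} below. \emph{LLN separation} means $g>g^\bk$.

\subsection{Main results}

\begin{theorem}[Dichotomy]\label{thm:main}
There is a universal $\e>0$ such that the following holds for $G\in\{F,L\}$, with constants $C,c>0$ depending on the laws of $\X,\Y$.
\begin{enumerate}[label=(\roman*)]
\item Suppose $g>g^\bk$. Then for some $\varsigma>0$,
\[
\E G_n=gn+O(1),\qquad \Var G_n=\varsigma^2n+O(1),
\]
and $\bigl((G_{2\lfloor ns/2\rfloor}-gns)/(\varsigma\sqrt n)\bigr)_{s\in[0,1]}$ converges in law to standard Brownian motion. Moreover, for integers $0<s_1<s_2<n$,
\begin{equation}\label{eq:pin}
\P\Bigl(\Q\bigl(\pi\text{ misses $\V$ during }[s_1,s_2]\bigr)>Ce^{-c(s_2-s_1)}\Bigr)\le Ce^{-c(s_2-s_1)^{1/3}}.
\end{equation}
\item Suppose $g=g^\bk$. Then
\begin{equation}\label{eq:sub}
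\Var G_n\le\E\bigl[(G_n-gn)^2\bigr]\le Cn^{1-\e}.
\end{equation}
If in addition $G=F$, or $\X$ is unbounded above, then
\begin{equation}\label{eq:depin}
\sum_{t=0}^n\E\,\Q\bigl(\pi(t)\le n^\e\bigr)\le Cn^{1-\e}.
\end{equation}
\end{enumerate}
\end{theorem}

The weights in \cite{Gin23} are positive and unbounded, with an exponential moment. The next corollary therefore contains the conjecture made there.

\begin{corollary}[Characterization of the bound phase]
The following are equivalent:
\begin{enumerate}[label=(\arabic*)]
\item LLN separation holds;
\item $\Var G_n\asymp n$, and the standardized $G_n$ is asymptotically Gaussian;
\item $\limsup_n n^{-1}\Var G_n>0$.
\end{enumerate}
If $G=F$, or $\X$ is unbounded above, they are also equivalent to each of:
\begin{enumerate}[label=(\arabic*),start=4]
\item the pinning estimate \eqref{eq:pin} holds;
\item $\limsup_n n^{-1}\sum_t\E\,\Q(\pi(t)=0)>0$.
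\end{enumerate}
\end{corollary}

\begin{proof}
Part (i) gives $(1)\Rightarrow(2)\Rightarrow(3)$ and $(1)\Rightarrow(4)\Rightarrow(5)$. If (1) fails, part (ii) rules out (3) and (5).
\end{proof}

Let $G^\full(u,u')$ be the free energy of all paths $u\to u'$ when every site of the full lattice carries an independent copy of $\X$. Its limit shape is $\gamma(z)=\lim_K\E G^\full(0,Kz)/K$. Most of our work goes into the following result.

\begin{theorem}[Polynomially subdiffusive fluctuations]\label{thm:full}
There is a universal $\e_0>0$ with the following property. For each $v_0<1$ there are $C,c>0$, depending on $v_0$ and the law of $\X$, such that for every lattice point $z=(x,n)$ with $|x|\le v_0n$,
\[
\P\bigl(|G^\full(0,z)-\gamma(z)|>n^{1/2-\e_0}\bigr)\le C\exp(-cn^{\e_0}).
\]
In particular $\Var G^\full(0,z)\le Cn^{1-2\e_0}$ and $0\le\gamma(z)-\E G^\full(0,z)\le Cn^{1/2-\e_0}$.
\end{theorem}

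\begin{remark}[Scope]
In Theorem \ref{thm:main}(i), the estimate \eqref{eq:pin}, the order of the variance, and the one-point Gaussian limit are due to \cite{Gin23} for positive unbounded weights. The $O(1)$ asymptotics, the invariance principle, and the wider class of weights are added here. Part (ii) and Theorem \ref{thm:full} are the main contributions. Our exponents are very small, and we do not approach the predicted variance $n^{2/3}$. We also do not locate the transition. The extra hypothesis for \eqref{eq:depin} at zero temperature is used to handle ties between geodesics.
\end{remark}

\subsection{Idea of proof}
In the bound phase, we write $G_n$ as the sum of its mixed differences in the two endpoints. Path crossing, as in \cite{AW99}, shows that a mixed difference is negligible unless a single excursion from the wall is competitive. This reduces Theorem \ref{thm:main}(i) to a weakly dependent stationary sequence.

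When $g=g^\bk$, Theorem \ref{thm:full} lets us build an excursion whose free energy falls short of $gn$ by at most $n^{1/2-\e}$. Since $\E G_n\le gn$, this leaves no room for diffusive fluctuations.

As in \cite{BSS26,AB26}, Theorem \ref{thm:full} is proved by induction on the scale. To make the variance contract, we partition time into nested intervals and sum the influences of the intervals at each level. Passing to a finer level at least doubles this sum, up to a conditional linear term in the Hoeffding decomposition. We bound that term by averaging over translations of the environment, an idea from \cite{BKS03} (see also \cite{DEP25}), and then applying the van den Berg--Kesten--Reimer inequality.

Two devices replace curvature of the limit shape. First, transversal distances are measured by second differences of the shape itself. Second, we never reroute a path within its own environment, which could be very costly near a corner of the shape. We instead insert fresh rows and reroute there. Insertion changes the length of the system, but its cost telescopes when we average over that length. To close the induction we pass from random to non-random fluctuations by coarse graining and fractional moments, in the spirit of \cite{Ale97,AZ13,CV06}.

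\subsection{Organization of the paper}
Section \ref{sec:pre} collects standard tools, and Section \ref{sec:bound} proves Theorem \ref{thm:main}(i). Section \ref{sec:aux} sets up the induction, Section \ref{sec:var} proves that the variance contracts, and Section \ref{sec:close} proves Theorem \ref{thm:full}. Section \ref{sec:unbound} proves Theorem \ref{thm:main}(ii).

\section{Preliminaries}\label{sec:pre}

\subsection{Notation}
The positive constants $C,c$ may change from line to line. We write $\|\cdot\|_p$ for the $L^p(\P)$ norm. To \emph{clip} a number at $\kappa$ is to replace it by the nearest point of $[-\kappa,\kappa]$. Ties between maximizers are broken by a fixed rule.

The shape $\gamma$ is homogeneous, superadditive, and even in $x$, and $\E G^\full(0,z)\le\gamma(z)$. It extends to a concave function on $\{|x|\le t\}$, which is nonincreasing in $|x|$ and Lipschitz on each cone $\{|x|\le v_0t\}$ with $v_0<1$.

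Let $G_n^\exc$ be the free energy of the \emph{excursions}, that is, the half-space paths $(0,0)\to(0,n)$ that meet $\V$ only at their endpoints. Removing the first and last steps gives
\begin{equation}\label{eq:exc}
\E G_n^\exc=g^\bk n+o(n).
\end{equation}

\subsection{Diffusive concentration}
\begin{lemma}\label{lem:conc}
Let $\Pi$ be a nonempty deterministic set of $t$-step paths from a fixed point, $t\ge2$. If the weights are independent and lie in $[-\kappa,\kappa]$, then
\begin{equation}\label{eq:azuma}
\E e^{\lambda(G(\Pi)-\E G(\Pi))}\le e^{\lambda^2\kappa^2t/2}\qquad(\lambda\in\R).
\end{equation}
If they are independent copies of $\X$ or $\Y$, then $\|G(\Pi)-\E G(\Pi)\|_4\le C\sqrt t\log^2t$, and for each $\eta>0$,
\[
\P\bigl(|G(\Pi)-\E G(\Pi)|>\eta t\bigr)\le C_\eta e^{-c_\eta t^{1/3}}.
\]
\end{lemma}

\begin{proof}
Changing one row changes $G(\Pi)$ by at most $2\kappa$, so \eqref{eq:azuma} is the bounded differences inequality. For general weights, clipping at $\kappa$ changes $G(\Pi)$ by at most $Ct^2e^{-c\kappa}$ in $L^4$. Take $\kappa=\log^2t$ for the moment bound and $\kappa=t^{1/3}$ for the tail bound.
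\end{proof}

\subsection{General tools}
Let $f$ be a square-integrable function of independent variables $\xi_1,\dots,\xi_M$, with Hoeffding decomposition $f=\sum_{\mathcal S}f_{\mathcal S}$. Then
\[
\sum_i\Var\E[f|\xi_i]=\sum_{|\mathcal S|=1}\|f_{\mathcal S}\|_2^2,\qquad \sum_i\E\Var\bigl(f|(\xi_j)_{j\ne i}\bigr)=\sum_{\mathcal S}|\mathcal S|\,\|f_{\mathcal S}\|_2^2 .
\]
Comparing coefficients gives
\begin{align}
\sum_i\Var\E[f|\xi_i]&\le\Var f,\label{eq:bessel}\\
2\Var f&\le\sum_i\E\Var\bigl(f|(\xi_j)_{j\ne i}\bigr)+\sum_i\Var\E[f|\xi_i].\label{eq:double}
\end{align}
We also use three published results.
\begin{enumerate}[label=(T\arabic*)]
\item\label{BK} \cite{BK85,Rei00}. For independent finite-valued variables, the probability that two events are forced by the values on two disjoint finite sets of coordinates is at most the product of their probabilities. (Countably many variables are covered by an increasing limit.)
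\item\label{Martin} \cite{Mar02}. For i.i.d.\ copies of $\xi\ge0$ on $\Z^2$, the expected maximal weight of a connected set of $n$ sites containing the origin is at most $Cn\int_0^\infty\P(\xi>s)^{1/2}\,ds$, with $C$ universal.
\item\label{Bil} \cite[Theorem 21.1]{Bil68}. Let $(\xi_i)$ be a centered, square-integrable, stationary sequence obtained by applying a fixed function to the shifts of an i.i.d.\ sequence. Suppose $\xi_0$ has approximations depending only on the coordinates in $[-l,l]$ whose $L^2$ errors are summable in $l$. If the asymptotic variance is positive, then Donsker's theorem holds for $(\xi_i)$.
\end{enumerate}

\section{The bound phase}\label{sec:bound}

In this section we assume $g>g^\bk$ and prove Theorem \ref{thm:main}(i). For even $s\le t$, let $G(s,t)$ be the half-space free energy from $(0,s)$ to $(0,t)$, with $G(s,s)=0$. For $s<t$, let $D(s,t)\ge0$ be its excess over the free energy of the excursions between these points.

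\subsection{Pinning}
We follow \cite{Gin23}. By \eqref{eq:exc} and Lemma \ref{lem:conc},
\begin{equation}\label{eq:gap}
\P\bigl(D(s,t)<c(t-s)\bigr)\le Ce^{-c(t-s)^{1/3}}.
\end{equation}
Let $\Pi$ be the set of half-space paths $(0,0)\to(0,n)$ that miss $\V$ during $[s_1,s_2]$. Decomposing at the last visit before $s_1$ and the first visit after $s_2$ gives $G(\Pi)\le G_n+\log\sum_{s<s_1,\,t>s_2}e^{-D(s,t)}$. A union bound in \eqref{eq:gap} yields
\begin{equation}\label{eq:miss}
\P\bigl(G(\Pi)>G_n+C-c(s_2-s_1)\bigr)\le Ce^{-c(s_2-s_1)^{1/3}}.
\end{equation}
This implies \eqref{eq:pin}.

\subsection{Free energy is a stationary sum}
Put $\mu(s,s+2)=G(s,s+2)$, and for $t-s\ge4$ put
\[
\mu(s,t)=G(s,t)-G(s+2,t)-G(s,t-2)+G(s+2,t-2).
\]
This variable depends only on the rows in $(s,t]$. By telescoping, $G_n=\sum_{0\le s<t\le n}\mu(s,t)$, where $s,t$ are even.

\begin{lemma}[Mixed differences decay]\label{lem:mu}
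$\|\mu(s,t)\|_2\le Ce^{-c(t-s)^{1/3}}$.
\end{lemma}

\begin{proof}
Let $t-s\ge4$. Any two half-space paths $(0,s)\to(0,t-2)$ and $(0,s+2)\to(0,t)$ meet. Exchange their tails at the first meeting. This is an energy-preserving bijection onto the intersecting pairs $\pi:(0,s)\to(0,t)$, $\pi':(0,s+2)\to(0,t-2)$. Moreover, $\pi$ meets every $\pi'$ unless $\pi$ is an excursion.

For $G=F$ we conclude that $0\le1-e^{-\mu(s,t)}\le e^{-D(s,t)}$. For $G=L$ we conclude that $\mu(s,t)=0$ whenever $D(s,t)>0$. Now apply \eqref{eq:gap}, using $\|\mu(s,t)\|_4\le C(t-s)$ on the exceptional event.
\end{proof}

The sequence $\xi_t=\sum_{s<t}\mu(s,t)$, $t\in2\Z$, is stationary, and
\[
\sup_n\Bigl|G_n-\sum_{0<t\le n}\xi_t\Bigr|\le\sum_{s<0<t}|\mu(s,t)|\in L^2.
\]
Hence $\E G_n=gn+O(1)$.

Next expand $\Var G_n$ into the covariances of pairs $\mu(s,t),\mu(s',t')$. A covariance vanishes unless the two intervals overlap. If they overlap and their union has length $l$, it is at most $Ce^{-cl^{1/3}}$ in absolute value, and the pair has $n/2+O(l)$ translates inside $[0,n]$. Therefore $\Var G_n=\varsigma^2n+O(1)$ for some $\varsigma\ge0$. Once we know $\varsigma>0$, the invariance principle follows from Lemma \ref{lem:mu} and \ref{Bil}.

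\subsection{The asymptotic variance is positive}\label{sec:pos}
Choose bounded intervals $I_-<I_+$, at distance $d>0$, that both have positive probability under the law of $\X$. Fix a large $k$. For odd $t\in(k,n-k)$, let $\mathcal R_t$ be the set of sites $(x,t)$ with $1\le x\le k$. Let $G_1$ and $G_2$ be the free energies of the paths that respectively hit and miss $\mathcal R_t$.

A path missing $\mathcal R_t$ misses $\V$ during $[t-k,t+k]$. By \eqref{eq:miss}, with probability at least $1/2$ we have $G_1\ge G_2+ck$ and $\max_{\mathcal R_t}|\omega|\le\sqrt k$. So, with probability at least $1/2$, the weights outside $\mathcal R_t$ are such that $G_1\ge G_2$ for \emph{every} assignment of values from $I_-\cup I_+$ to $\mathcal R_t$.

In that case, moving all weights of $\mathcal R_t$ from $I_-$ to $I_+$ raises $G_n$ by at least $d/2$. In no case does it lower $G_n$. Thus $\Var\E[G_n\,|\,\omega|_{\mathcal R_t}]\ge c_k>0$. Summing over $t$ with \eqref{eq:bessel} gives $\varsigma>0$. \qed

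\section{An auxiliary model with jumps}\label{sec:aux}

The fluctuations of $G^\full$ are diffusive in the directions $|x|=t$. To run an induction over all directions at once, we let paths make occasional costly horizontal jumps. The same construction reduces positive temperature to zero temperature.

\subsection{Definition and basic properties}
Fix $\e_0\in(0,10^{-3}]$, to be chosen later, and let $n$ be large in terms of $\e_0$. Take an even $b\in[n^{0.9}/2,2n^{0.9}]$, and set
\[
\kappa=n^{\e_0},\qquad S=\kappa^2\sqrt b.
\]
Round the full-space weights down to multiples of $1/n$ and clip them at $\kappa$. The new weights take finitely many values. Let $\wh G$ denote their free energy.

\emph{Slab} $i$ consists of the rows in $((i-1)b,ib]$. A \emph{link} from $x$ to $y$ in slab $i$ is a triple $(x,x',y)\in\Z^3$ with $|y-x'|\le b/2$. Its weight is
\[
-(x'-x)^2+S^{-1}\wh G\bigl((2x',(i-1)b),(2y,ib)\bigr).
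\]
A \emph{chain} from $(x,s)\in\Z^2$ to $(y,t)\in\Z^2$ is a concatenation of links in the slabs $s+1,\dots,t$. Let $A((x,s),(y,t))$ be the maximal total weight of such a chain, with $A(u,u)=0$. Abbreviate $A(y,t)=A((0,0),(y,t))$.

By superadditivity, $\Gamma(v,1)=\lim_t\E A(\lfloor vt\rfloor,t)/t$ defines a concave homogeneous function $\Gamma$ on $\R\times(0,\infty)$, and $\E A\le\Gamma$. Put $R(u,u')=A(u,u')-\Gamma(u'-u)$, and define $R(y,t)$ likewise.

\begin{theorem}\label{thm:aux}
There are universal constants $\chi\in[2/5,1/2)$ and $C_0\ge130$ such that, with $\sigma_t=C_0t^\chi$,
\begin{equation}\label{eq:IH}
\E\exp\bigl(|R(y,t)|/\sigma_t\bigr)\le2\qquad\text{for all }y\in\Z
\end{equation}
whenever $1\le t\le n^{0.2}$.
\end{theorem}

The proof uses independence, translation invariance, and the following properties.

\begin{lemma}\label{lem:basic}
\leavevmode
\begin{enumerate}[label=(\alph*)]
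\item The sequence $y\mapsto\E A(y,t)$ is concave.
\item $\E\exp(|R(y,t)|/(4t))\le2$ for all $y$ and all $t\ge1$.
\item $2\Gamma(v,1)-\Gamma(v+8,1)-\Gamma(v-8,1)\le130$ for all $v$, and $\Gamma(v,1)/|v|\to-\infty$ as $|v|\to\infty$.
\item Each chain with at most $n^{0.2}$ links has a \emph{support}, a finite random set of sites in its slabs, with two properties. First, changing the weights outside the support lowers the weight of the chain by at most $1$. Second, if optimal chains $u\to u'$ and $\bar u\to\bar u'$ cross the same slabs and their supports meet, then
\begin{equation}\label{eq:cross}
A(u,\bar u')+A(\bar u,u')\ge A(u,u')+A(\bar u,\bar u')-1.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Call a kernel $P$ supermodular if $P(x,y)+P(x',y')\ge P(x,y')+P(x',y)$ whenever $x\le x'$ and $y\le y'$. The free energy across a slab is supermodular by exchanging tails of crossing paths, and so is $-(y-x)^2$. Max-plus products preserve this property: take optimal intermediate points for $(x,y')$ and $(x',y)$, and apply the inequality in a factor where the two routes cross. Hence $A$ is supermodular, and translation invariance gives (a).

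(b) Let $\phi_0(z)=\E\wh G(0,(2z,b))/S$ for $|z|\le b/2$, and let $\phi(y)=\max_{z+j=y}[\phi_0(z)-j^2]$. The sequence $\phi_0$ is concave by the argument in (a). So $\phi$, a supremal convolution of concave sequences, is concave. Extend it to $\R$ by linear interpolation.

Let $v=y/t$, and let $\beta$ be a supergradient of $\phi$ at $v$. For fixed $z$, the expression $\phi_0(z)-j^2-\phi(v)-\beta(z+j-v)$ is a quadratic in $j$ with leading coefficient $-1$, and it is nonpositive on $\Z$. Therefore
\[
\sum_{z,j}\exp\bigl(\kappa[\phi_0(z)-j^2-\phi(v)-\beta(z+j-v)]\bigr)\le Cb.
\]
By \eqref{eq:azuma}, a centered link weight has exponential moment at most $e^{1/2}$ at $\pm\kappa$. Bounding the maximum over chains by a sum gives
\[
\E e^{\kappa(A(y,t)-t\phi(v))}\le(Cb)^t\le e^{\kappa t}.
\]
Some deterministic chain, with steps $\lfloor v\rfloor$ and $\lceil v\rceil$, has mean weight $t\phi(v)$. So the same bound holds with the opposite sign in the exponent on the left. By Jensen's inequality, $\phi\le\Gamma(\cdot,1)\le\phi+1$ and $\E e^{|R(y,t)|}\le2e^{2t}$. This gives (b), since $2^{1/4}e^{1/2}<2$.

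(c) Changing $j$ to $j\pm1$ shows that the second differences of $\phi$ on $\Z$ are at least $-2$. Hence $2\phi(v)-\phi(v+8)-\phi(v-8)\le128$. Also $\phi$ decays quadratically. Now use $\phi\le\Gamma(\cdot,1)\le\phi+1$.

(d) For $G=L$, the support of a link is a geodesic for its slab crossing, without the first site. For $G=F$, it is the set of sites in the slab that the polymer for this crossing visits with probability at least $b^{-3}$. At most $2b^2$ sites are accessible, so the paths inside the support carry at least half of the partition function. The support of a chain is the union over its links. The first property follows from $n^{0.2}\log2\le S$.

Forcing a crossing through a site of its support lowers $\wh G$ by at most $3\log b$. Do this for both chains at a common site and exchange their tails. This gives \eqref{eq:cross}, since $6\log b\le S$.
\end{proof}

\textbf{From here until the end of Section \ref{sec:ind}, we fix $T\le n^{0.2}$ and assume \eqref{eq:IH} for all $t<T$.} Throughout this argument the constants $C,c$ are universal. In particular they do not depend on $\chi\in[2/5,1/2)$ or $C_0\ge130$, which are chosen last.

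\subsection{Transversal scales}
Fix a direction $v\in\R$ and a supergradient $\theta$ of $\Gamma(\cdot,1)$ at $v$. The \emph{offset} of a point is $\off(x,t)=x-vt$. Put
\[
\wt\Gamma(x,s)=\Gamma(vs+x,s)-s\Gamma(v,1)-\theta x\le0.
\]
If $u,u'$ have time difference $s$ and offset difference $x$, put
\[
\wt A(u,u')=A(u,u')-s\Gamma(v,1)-\theta x=R(u,u')+\wt\Gamma(x,s).
\]
The subtracted terms are additive along chains, so optimal chains are unchanged.

Define $w_t>0$ by
\[
\wt\Gamma(w_t,t)+\wt\Gamma(-w_t,t)=-\sigma_t.
\]
By concavity and Lemma \ref{lem:basic}(c), $w_t$ exists, is unique, and satisfies $w_1\ge8$.

\begin{lemma}
For $t\ge1$ and $\lambda\ge1$,
\begin{gather}
\lambda^\chi w_t\le w_{\lambda t}\le\lambda w_t,\label{eq:w}\\
\wt\Gamma(x,s)\ge-\sigma_t\qquad\text{if }|x|\le w_t\text{ and }s\ge t.\label{eq:low}
\end{gather}
Moreover, there is $\alpha_t$ with $|\alpha_t|=\sigma_t/(4w_t)$ such that
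\begin{equation}\label{eq:up}
\wt\Gamma(x,s)\le\alpha_tx+\frac st\sigma_t-\frac{\sigma_t|x|}{4w_t}\qquad\text{for all }x\in\R,\ s>0.
\end{equation}
\end{lemma}

\begin{proof}
The function $\Delta_t(x)=-\wt\Gamma(x,t)-\wt\Gamma(-x,t)$ is convex and vanishes at $0$, and $\Delta_{\lambda t}(x)=\lambda\Delta_t(x/\lambda)$. So $\Delta_{\lambda t}(\lambda^\chi w_t)\le\sigma_{\lambda t}\le\Delta_{\lambda t}(\lambda w_t)$, which is \eqref{eq:w}. The bound \eqref{eq:low} holds because $\wt\Gamma$ is nonpositive, concave in $x$, and nondecreasing in $s$.

Choose $\iota\in\{\pm1\}$ with $\wt\Gamma(\iota w_t,t)\le-\sigma_t/2$. Concavity gives $\wt\Gamma(x,t)\le\sigma_t/2-\sigma_t(\iota x)_+/(2w_t)$ for all $x$. Write $(\iota x)_+=(|x|+\iota x)/2$ and use homogeneity to get \eqref{eq:up}.
\end{proof}

The induction hypothesis and \eqref{eq:low} give the basic cost of a connection:
\begin{equation}\label{eq:connect}
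\E\wt A(u,u')\ge-2\sigma_k\quad\text{if $u,u'$ have time difference $k<T$ and }|\off u'-\off u|\le w_k.
\end{equation}
Set $o_t=(\lfloor vt\rfloor,t)$ and $Z_t=\wt A(o_0,o_t)$. For $t<T$ we have $-2\sigma_t\le\E Z_t\le0$ and $\|Z_t\|_4\le C\sigma_t$.

\subsection{Inserting fresh slabs}
Fix integers $1\le k<T$ and $0\le s_1<s_2\le t$. We define two variants of $Z_t$.
\begin{itemize}
\item In $Z_t^{\rm jump}$, the chain may make a free horizontal jump of size at most $w_k/2$ at each of the times $s_1,s_2$. We maximize the sum of the values of $\wt A$ on the three resulting pieces.
\item In $Z_t^{\rm grid}$, the chain must lie in $\lfloor w_k/2\rfloor\Z$ at the times $s_1,s_2$.
\end{itemize}
Clearly $Z_t^{\rm grid}\le Z_t\le Z_t^{\rm jump}$.

\begin{lemma}[Insertion]\label{lem:insert}
We have $\E Z_t^{\rm jump}\le\E Z_{t+2k}+4\sigma_k$. If $s_1$, $s_2-s_1$ and $t-s_2$ are all at least $2k$, then $\E Z_t^{\rm grid}\ge\E Z_{t-4k}-8\sigma_k$.
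\end{lemma}

\begin{proof}
Cut the environment at $s_1$ and $s_2$, and insert $k$ independent slabs at each cut. Translate the two later parts horizontally by deterministic integers, so that offsets change by less than $1$ and $o_t$ goes to $o_{t+2k}$. The new environment has the original law. Take the three optimal pieces for $Z_t^{\rm jump}$ and join them across the inserted slabs. The points to be joined are independent of those slabs, and their offsets differ by at most $w_k/2+2\le w_k$. Two applications of \eqref{eq:connect} give the first bound.

For the second, cut an optimal chain for $Z_{t-4k}$ at the times $s_1-k$ and $s_2-3k$. Insert $2k$ slabs at each cut and translate as before. Cross the $i$th inserted part through a grid point at time $s_i$ whose offset is within $w_k/2$ of the offset on entry. Now apply \eqref{eq:connect} four times.
\end{proof}

\subsection{Coarse graining}
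Let $3m<T$, and let $0=s_0<\dots<s_K=t$ have gaps at most $m$. Put
\[
h=\frac{\sigma_m}{8w_m},\qquad A_m(u,u')=\wt A(u,u')-\alpha_m(\off u'-\off u).
\]
For $u$ at time $s_{i-1}$, define
\[
U_i(u)=\max_{u'\text{ at time }s_i}\bigl[A_m(u,u')+h|\off u'-\off u|\bigr].
\]
Consider points $u_i$ at the times $s_i$, with $u_0=o_0$ and $u_K=o_t$. Their \emph{losses} are
\begin{equation}\label{eq:loss}
\ell_i=U_i(u_{i-1})-A_m(u_{i-1},u_i)\ge h|\off u_i-\off u_{i-1}|.
\end{equation}
Let $V$ be the supremum of $\sum_i[A_m(u_{i-1},u_i)+\ell_i/2]$ over all such sequences.

\begin{lemma}[Coarse graining]\label{lem:coarse}
$\E e^{V/(2\sigma_m)}\le C^K$ and $\E e^{-Z_t/(2\sigma_m)}\le C^K$.
\end{lemma}

\begin{proof}
At each time, \emph{cell} $j$ is the set of points with offset in $[jw_m,(j+1)w_m)$. Let $A^*$ be the maximum of $A_m(u,u')$ over $u$ in cell $j$ at time $s_{i-1}$ and $u'$ in cell $j'$ at time $s_i$. Fix $u^-$ in cell $j$ at time $s_{i-1}-m$, and $u^+$ in cell $j'$ at time $s_i+m$.

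The maximizing pair depends only on the slabs in $(s_{i-1},s_i]$. Connect it to $u^\pm$ and average over the other slabs. By \eqref{eq:connect} and \eqref{eq:up},
\[
A^*\le\E\bigl[R(u^-,u^+)\,\big|\,\text{slabs in }(s_{i-1},s_i]\bigr]+C\sigma_m-\sigma_m|j-j'|/4.
\]
Since $\sigma_{3m}\le2\sigma_m$, Jensen's inequality gives $\E e^{A^*/(2\sigma_m)}\le Ce^{-|j-j'|/8}$. Let $U_i^*(j)$ be the maximum of $U_i$ on cell $j$. The term $h|\off u'-\off u|$ is at most $\sigma_m(|j-j'|+1)/8$, so summing over $j'$ gives $\E e^{U_i^*(j)/(2\sigma_m)}\le C$.

If $u_i$ lies in cell $j_i$, then by \eqref{eq:loss},
\[
A_m(u_{i-1},u_i)+\frac{\ell_i}2=U_i(u_{i-1})-\frac{\ell_i}2\le U_i^*(j_{i-1})-\frac{\sigma_m}{16}\bigl(|j_i-j_{i-1}|-1\bigr).
\]
Exponentiate, sum over all sequences of cells, and use independence in $i$. This proves the first bound. The second follows from $Z_t\ge\sum_i\wt A(o_{s_{i-1}},o_{s_i})$, independence, \eqref{eq:IH}, and \eqref{eq:low}.
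\end{proof}

The sums of $A_m$ and of $\wt A$ along a sequence differ by $|\alpha_m\off o_t|\le\sigma_m$. Hence $Z_t\le V+\sigma_m$, and
\begin{equation}\label{eq:totalloss}
\sum_i\ell_i\le2(V-Z_t+2\sigma_m)\qquad\text{whenever}\quad\sum_i\wt A(u_{i-1},u_i)\ge Z_t-\sigma_m.
\end{equation}
In particular, the optimal chain satisfies
\begin{equation}\label{eq:meanloss}
\E\sum_i\ell_i\le CK\sigma_m.
\end{equation}

\begin{lemma}[From first moments to exponential moments]\label{lem:tail}
For each $\eta>0$ there are $C_\eta,\eta'>0$ such that the following holds when $T$ is large in terms of $\eta$. Let $T/2\le t\le T$ and $y\in\Z$, and put $\xi=|R(y,t)-a|/\sigma_T$, where $a$ is a constant with $|a|\le\sigma_T$. Then $\E e^{\xi/\eta}\le C_\eta$. If $\E\xi\le\eta'$, then $\E e^{\xi/\eta}\le2$.
\end{lemma}

\begin{proof}
Take $v=y/t$, so that $Z_t=R(y,t)$. Choose $K=K(\eta)\ge10$ such that $m=\lceil T/K\rceil$ satisfies $2\sigma_m\le\eta\sigma_T$. Lemma \ref{lem:coarse} gives the first claim. For the second, $e^x\le1+xe^x$ and Cauchy--Schwarz give
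\[
\E e^{\xi/\eta}\le1+(\E\xi/\eta)^{1/2}(\E e^{3\xi/\eta})^{1/2}.
\]
Apply the first claim with $\eta/3$.
\end{proof}

\section{Variance contracts}\label{sec:var}

\begin{proposition}\label{prop:var}
Let $\eta>0$. Suppose that $\chi$ is close enough to $1/2$ and $T$ is large enough, both in terms of $\eta$ only. Then for each $v\in\R$,
\[
\Var A(\lfloor vt\rfloor,t)\le\eta^2\sigma_T^2
\]
for all but at most $\eta T$ integers $t\in[T/2,T)$.
\end{proposition}

\subsection{Scales and good lengths}
Take a large integer $J=J(\eta)$, and put
\[
r=4^J,\qquad M=r^{20},\qquad N=M^J.
\]
Note that $\log N\le CJ^2$. We assume $N^{1/2-\chi}\le3/2$ and $T\ge N^{400}$.

For $0\le j\le J$, the times $\lfloor it/M^j\rfloor$ cut $(0,t]$ into $M^j$ \emph{intervals of level $j$}. These partitions are nested. Define
\[
m_j=\lceil T/M^j\rceil,\qquad \tau_j=\sigma_TM^{-j/2},\qquad\Lambda_j=\tau_j\log^2N.
\]
Intervals of level $j$ have length at most $m_j$, and $\tau_j\le\sigma_{m_j}\le2\tau_j$.

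Put $k_0=\lceil TN^{-300}\rceil$ and $k_j=r^{10}m_j$ for $1\le j\le J$. Define
\[
e_0(t)=\E Z_t-\E Z_{t-4k_0}+8\sigma_{k_0},\qquad e_j(t)=\E Z_{t+2k_j}-\E Z_t+4\sigma_{k_j}.
\]
These numbers are nonnegative by Lemma \ref{lem:insert}. Summing over $t\in[T/2,T-2k_1)$ and telescoping gives
\[
\sum_te_j(t)\le8k_j\sigma_T+8T\sigma_{k_j}\le16T\sigma_{k_j}\qquad(0\le j\le J).
\]
Call $t\in[T/2,T-2k_1)$ \emph{good} if $e_j(t)\le r\sigma_{k_j}$ for all $0\le j\le J$. By Markov's inequality, at most $CJT/r\le\eta T$ integers in $[T/2,T)$ are not good.

Fix a good $t$ and write $Z=Z_t$. For an interval $I$, let $\omega_I$ denote the weights in its slabs, and put $\xi_I=Z-\E[Z|\omega_{I^c}]$.

\subsection{The influence of an interval}
\begin{lemma}\label{lem:infl}
If $I$ has level $j$, then $\|(|\xi_I|-\Lambda_j)_+\|_2\le N^{-10}\sigma_T$.
\end{lemma}

\begin{proof}
First let $I$ have level $J$. Choose consecutive cut times $0<s_1<s_2<t$ of level $J$ that include every endpoint of $I$ other than $0$ and $t$. Form $Z^{\rm grid}$ with these times and $k=k_0$. Since $t$ is good and $\chi\ge2/5$,
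\[
\P(Z-Z^{\rm grid}>\tau_J)\le r\sigma_{k_0}/\tau_J\le N^{-100}.
\]
Apply Lemma \ref{lem:coarse} to the partition of level $J$. With probability at least $1-2e^{-N}$ we have $V-Z\le CN\sigma_{m_J}$. Outside these two exceptional events, \eqref{eq:loss} and \eqref{eq:totalloss} show that the optimal grid chain has offset at most $CNw_{m_J}\le N^2w_T$ in absolute value at all cut times.

By \eqref{eq:w}, at most $9N^{302}$ grid points at a given time have such an offset. The maximum restricted to these points has the form
\[
\max_{u,u'}\,[c(u,u')+R(u,u')],
\]
where $(u,u')$ ranges over at most $N^C$ deterministic pairs at the two ends of $I$, and $c(u,u')$ depends only on $\omega_{I^c}$. By \eqref{eq:IH}, all these $|R(u,u')|$ are at most $C\tau_J\log N$, except with probability $N^{-100}$. So, except with probability $CN^{-100}$, $Z$ is within $C\tau_J\log N$ of a function of $\omega_{I^c}$.

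Let $Z^I$ be the value of $Z$ after resampling $\omega_I$, and let $\rho=C\tau_J\log N$. We have shown that $\P(|Z-Z^I|>\rho)\le CN^{-100}$. Since $\|Z\|_4\le C\sigma_T$,
\begin{equation}\label{eq:rem}
\|(|Z-Z^I|-\rho)_+\|_2\le CN^{-25}\sigma_T.
\end{equation}

Now let $I$ have level $j$, and list its subintervals of level $J$ as $I_1,\dots,I_K$, where $K=M^{J-j}$. Let $\mathcal F_i$ be generated by $\omega_{I^c},\omega_{I_1},\dots,\omega_{I_i}$. Then $\xi_I=\sum_i\E[Z-Z^{I_i}|\mathcal F_i]$.

Clip each $Z-Z^{I_i}$ at $\rho$. By \eqref{eq:rem}, this changes the sum by at most $CN^{-24}\sigma_T$ in $L^2$. The clipped variable changes sign when $\omega_{I_i}$ is exchanged with its resampled copy. Hence the new summands are martingale differences bounded by $\rho$. As $K\rho^2=C\tau_j^2\log^2N$, Azuma's inequality shows that the excess of the absolute value of their sum over $\Lambda_j$ has $L^2$ norm at most $C\sigma_Te^{-c\log^2N}$.
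\end{proof}

\subsection{The linear term}
For a random variable $f$ and an interval $B$ of level $j-1$, define
\[
\mathcal L_B(f)=\sum_{I\subset B}\E\Var\bigl(\E[f|\omega_{B^c},\omega_I]\,\big|\,\omega_{B^c}\bigr),
\]
where $I$ runs over the $M$ subintervals of level $j$. The square root of $\mathcal L_B$ is a seminorm, and $\mathcal L_B(f)\le\|f\|_2^2$ by \eqref{eq:bessel}.

\begin{lemma}[The linear term is small]\label{lem:linear}
For $1\le j\le J$,
\[
\sum_{B\text{ of level }j-1}\mathcal L_B(Z)\le Cr^{-1/2}\sigma_T^2\log^4N.
\]
\end{lemma}

\begin{proof}
Write $m=m_j$, $k=k_j$, $\Lambda=\Lambda_j$, and $W=r^2w_m$. By \eqref{eq:w}, $w_k\ge r^4w_m=r^2W$. Losses, and the number $h$, refer to the partition of level $j$.

\medskip\noindent\emph{Step 1: averaging over translations.}
Fix $B$. For an integer $0\le a\le w_k/2$, let $\omega^a$ be the environment in which the weight at each site $(x,s)$ in the slabs of $B$ is replaced by the weight at $(x+2a,s)$. Put $Z^a=Z(\omega^a)$.

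Take the optimal chain for $\omega^a$ and move its part in $B$ to the right by $a$. We call the result the \emph{displaced chain}. It has the same weight in $\omega$, and it makes a free jump of size $a$ at each end of $B$. Thus both $Z$ and $Z^a$ are at most $Z^{\rm jump}$, formed at the ends of $B$. They have the same mean, so goodness of $t$ gives
\[
\E|Z^a-Z|\le2e_j(t)\le2r\sigma_k\le4r^{-4}\tau_{j-1}.
\]

Since $\E[Z^a|\omega_{B^c}]=\E[Z|\omega_{B^c}]$, the variable $Z^a-Z$ is the difference of two variables distributed as $\xi_B$. By Lemma \ref{lem:infl},
\[
\E(Z^a-Z)^2\le4\Lambda_{j-1}\E|Z^a-Z|+CN^{-20}\sigma_T^2\le Cr^{-4}\tau_{j-1}^2\log^2N.
\]
From now on, let $a$ be uniform on its range and independent of $\omega$. Let $Z_B^{\rm av}$ be the average of $Z^a$ over $a$. Then
\begin{equation}\label{eq:avg}
\sum_B\mathcal L_B(Z)\le2\sum_B\mathcal L_B(Z_B^{\rm av})+Cr^{-4}\sigma_T^2\log^2N.
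\end{equation}

\medskip\noindent\emph{Step 2: reduction to an intersection probability.}
Fix $I\subset B$ of level $j$. Build a second system, marked by bars, that has the same $\omega_{B^c}$ and $\omega_I$ but an independent copy of $(a,\omega_{B\setminus I})$. Let $\mathsf M_I$ be the event that the parts in $I$ of the two displaced chains have intersecting supports.

Freeze everything except $\omega_I$. Let $f$ and $\bar f$ be the values of $Z^a$ in the two systems, each centered by its mean over $\omega_I$. Unconditionally, each is distributed as $\xi_I$. The term of $\mathcal L_B(Z_B^{\rm av})$ indexed by $I$ equals $\E\Cov_I(f,\bar f)$, where the subscript $I$ denotes integration over $\omega_I$ only.

Suppose $f>s$, $\bar f>s'$, and $\mathsf M_I$ fails. By Lemma \ref{lem:basic}(d), the events $\{f>s-1\}$ and $\{\bar f>s'-1\}$ are then forced by disjoint sets of weights. So \ref{BK} gives
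\[
\P_I(f>s,\bar f>s')\le\P_I(\mathsf M_I)+\P_I(f>s-1)\,\P_I(\bar f>s'-1).
\]
Subtract $\P_I(f>s)\P_I(\bar f>s')$ and integrate over $(s,s')\in[-\Lambda,\Lambda]^2$. The left side becomes the covariance of $f$ and $\bar f$ clipped at $\Lambda$. The right side is at most $4\Lambda^2\P_I(\mathsf M_I)+4\Lambda+1$. By Lemma \ref{lem:infl} and Cauchy--Schwarz, removing the clipping costs at most $CN^{-10}\sigma_T^2$ in expectation. Since $\Lambda\ge r$ and $\Lambda^2\ge\sigma_T^2/N$,
\begin{equation}\label{eq:cov}
\E\Cov_I(f,\bar f)\le C\Lambda^2\bigl(\P(\mathsf M_I)+1/r\bigr).
\end{equation}

\medskip\noindent\emph{Step 3: intersecting chains are close.}
Let the first displaced chain enter $I$ at offset $p_I$ and leave at offset $p_I'$, with loss $\ell_I$. Use bars for the second. Each loss has the same law as the loss of the original optimal chain in $I$.

On $\mathsf M_I$, the inequality \eqref{eq:cross} holds, and it remains true with $A_m$ in place of $A$. Bound its left side using the definition of $U_i$. This gives
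\[
h\bigl(|\bar p_I'-p_I|+|p_I'-\bar p_I|\bigr)\le\ell_I+\bar\ell_I+1.
\]
With \eqref{eq:loss} and the triangle inequality, we obtain
\begin{equation}\label{eq:near}
h|p_I-\bar p_I|\le\ell_I+\bar\ell_I+1\qquad\text{on }\mathsf M_I.
\end{equation}

Split the subintervals of $B$ into \emph{groups} of $r$ consecutive intervals. Call $I$ \emph{costly} if $\bar\ell_I>hW$, or if the total loss of the first chain in the group of $I$ exceeds $hW$. Since $hW=r^2\sigma_m/8$, Markov's inequality and \eqref{eq:meanloss} give
\begin{equation}\label{eq:costly}
\sum_B\sum_{I\subset B}\P(I\text{ is costly})\le CM^j/r.
\end{equation}

Fix a group. Let the first chain enter it at an offset in $[i_*W,(i_*+1)W)$, where $i_*\in\Z$. Suppose $I$ is in this group, $I$ is not costly, and $\mathsf M_I$ occurs. Then \eqref{eq:loss} and \eqref{eq:near} give $|\bar p_I-i_*W|\le5W$.

\medskip\noindent\emph{Step 4: independent intervals cannot predict a common location.}
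For $i\in\Z$, put
\[
q_I(i)=\P\bigl(|\bar p_I-iW|\le5W\,\big|\,\omega_{B^c},\omega_I\bigr).
\]
Given $(\omega_{B^c},\omega_I)$, the variables $\bar p_I$ and $i_*$ are independent. Hence $\P(|\bar p_I-i_*W|\le5W)=\E q_I(i_*)$.

The functions $q_I$ have three properties. First, $\sum_iq_I(i)\le11$. Second, given $\omega_{B^c}$, they are independent for different $I$. Third,
\[
\E[q_I(i)|\omega_{B^c}]\le CW/w_k\le Cr^{-2}.
\]
The third holds because $\bar p_I-\bar a$ and $\omega_{B^c}$ are functions of the translated environment, which is independent of $\bar a$. Summing over $I$ in the group and separating the diagonal terms, we get
\[
\E\Bigl(\sum_Iq_I(i_*)\Bigr)^2\le\sum_{i\in\Z}\E\Bigl(\sum_Iq_I(i)\Bigr)^2\le11r+r^2\cdot11\cdot Cr^{-2}\le Cr.
\]
So each of the $M^j/r$ groups has $\sum_I\E q_I(i_*)\le C\sqrt r$. Together with \eqref{eq:costly}, this shows
\[
\sum_B\sum_{I\subset B}\P(\mathsf M_I)\le CM^jr^{-1/2}.
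\]
Since $M^j\Lambda^2=\sigma_T^2\log^4N$, the lemma follows from \eqref{eq:avg} and \eqref{eq:cov}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:var}]
Let $\mathcal I_j=\sum_I\E\xi_I^2$, summed over the intervals of level $j$. Then $\mathcal I_0=\Var Z$, and $\mathcal I_J\le C\sigma_T^2\log^4N$ by Lemma \ref{lem:infl}. For each $B$ of level $j-1$, apply \eqref{eq:double} conditionally on $\omega_{B^c}$. Summing over $B$ and using Lemma \ref{lem:linear} gives
\[
2\mathcal I_{j-1}\le\mathcal I_j+Cr^{-1/2}\sigma_T^2\log^4N.
\]
Iterating,
\[
\Var Z\le C(2^{-J}+r^{-1/2})\sigma_T^2\log^4N\le CJ^82^{-J}\sigma_T^2.
\]
This is at most $\eta^2\sigma_T^2$ for large $J$.
\end{proof}

\section{Full-space fluctuations are polynomially subdiffusive}\label{sec:close}

\subsection{Proof of Theorem \ref{thm:aux}}\label{sec:ind}
To close the induction, we must control the mean as well as the variance.

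\begin{lemma}\label{lem:mean}
Let $\zeta\in(0,1/10)$. Suppose that $\chi$ is close enough to $1/2$ and $T$ is large enough, both in terms of $\zeta$ only. Then $\E|R(y,T)|\le C\zeta^{2/5}\sigma_T$ for all $y$.
\end{lemma}

\begin{proof}
Work in the direction $v=y/T$. Put $k=\lceil\zeta T\rceil$ and $q=\lfloor w_k/2\rfloor$. Then $q\ge\zeta w_T/4$ by \eqref{eq:w}. We will choose an integer $J_0$ large in terms of $\zeta$, and then $\eta<\zeta/(4J_0+8)$ small.

\medskip\noindent\emph{Step 1: a progression of endpoints with small variance.}
Call $(x,t)$, with $T/2\le t<T$, \emph{bad} if $\Var A(x,t)>\eta^2\sigma_T^2$. Each point $(x,t)$ equals $(\lfloor v't\rfloor,t)$ for an interval of directions $v'$ of length at least $1/T$. Integrate Proposition \ref{prop:var} over $|v'-v|\le2(J_0+2)q/T$. It follows that at most $(4J_0+8)\eta qT<\zeta qT$ bad points have offset at most $(J_0+1)q$ in absolute value.

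There are at least $\zeta qT$ points $(y_0,t)$ with $T-2k\le t\le T-k$ and offset in $[0,q)$. Their progressions $\{(y_0+jq,t):|j|\le J_0\}$ are disjoint. So we can fix one whose progression contains no bad point. Write
\[
x_0=y_0-vt,\qquad \wt A_j=\wt A\bigl(o_0,(y_0+jq,t)\bigr),\qquad d=-\E\wt A_0\in[0,2\sigma_T].
\]

\medskip\noindent\emph{Step 2: restricting to a grid is cheap.}
Let $Y_K$ be the value of $\wt A(o_0,(Ky_0,Kt))$ restricted to chains that lie in $iy_0+q\Z$ at time $it$ for every $i$. We claim that
\begin{equation}\label{eq:YK}
\liminf_{K\to\infty}\E Y_K/K\ge-5\sigma_k.
\end{equation}
Take an optimal chain from $o_0$ to a point at time $K(t-2k)$ whose offset is within $1$ of $Kx_0$. By the definition of $\Gamma$ and by \eqref{eq:low}, its value of $\wt A$ has mean $K\wt\Gamma(x_0,t-2k)+o(K)\ge-K\sigma_k+o(K)$.

Cut the chain into $K$ pieces of equal duration. Insert $k$ fresh slabs before and after each piece, translating the pieces so that offsets change by less than $1$. As in Lemma \ref{lem:insert}, join the pieces through the nearest grid points. There are $2K$ connections, each of mean at least $-2\sigma_k$. This proves \eqref{eq:YK}.

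\medskip\noindent\emph{Step 3: a fractional moment bound.}
Lemma \ref{lem:basic}(a) and \eqref{eq:up} give numbers $\beta_1,\beta_2$ such that, for all $j\in\Z$,
\[
\E\wt A_j\le-d+\beta_1j,\qquad\E\wt A_j\le2\sigma_T+\beta_2j-\zeta\sigma_T|j|/16.
\]
Average these bounds with weights $1-\zeta$ and $\zeta$. For some $\beta$,
\[
\E\wt A_j-\beta j\le-d+4\zeta\sigma_T-\zeta^2\sigma_T|j|/16.
\]

Let $\lambda=1/(\zeta^2\sigma_T)$. By Lemma \ref{lem:tail}, $\E e^{\lambda(\wt A_j-\E\wt A_j)}\le C_\zeta$ for all $j$. Choose $J_0$ so that $C_\zeta\sum_{|j|>J_0}e^{-|j|/16}\le1$. If $\eta$ is small enough, the same lemma bounds this exponential moment by $2$ for $|j|\le J_0$. Therefore
\[
\sum_j\E e^{\lambda(\wt A_j-\beta j)}\le Ce^{\lambda(-d+4\zeta\sigma_T)},
\]
with $C$ universal.

Along a chain counted by $Y_K$, the increments $j$ of the grid index sum to zero. By independence, $\E e^{\lambda Y_K}$ is at most the $K$th power of the last sum. Jensen's inequality and \eqref{eq:YK} now give
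\[
d\le5\sigma_k+4\zeta\sigma_T+C\zeta^2\sigma_T\le C\zeta^{2/5}\sigma_T.
\]

\medskip\noindent\emph{Step 4: conclusion.}
We have $R(y,T)\ge\wt A_0+\wt A((y_0,t),(y,T))$. The first term has $L^1$ norm at most $d+\eta\sigma_T$. The second has $L^1$ norm at most $2\sigma_{2k}$, by \eqref{eq:IH} and \eqref{eq:low}. This bounds the mean of the negative part of $R(y,T)$. The positive part has no larger mean, because $\E R(y,T)\le0$.
\end{proof}

We can now fix the constants. Let $\eta'$ be given by Lemma \ref{lem:tail} with $\eta=1$. Choose $\zeta$ so that the bound in Lemma \ref{lem:mean} is at most $\eta'\sigma_T$. Then choose $\chi<1/2$ and $T_0$ so that both lemmas apply for $T\ge T_0$. Finally put $C_0=\max(130,4T_0)$.

For $T<T_0$, the bound \eqref{eq:IH} at time $T$ follows from Lemma \ref{lem:basic}(b). For $T\ge T_0$, the two lemmas deduce it from the bounds at earlier times. \qed

\subsection{Proof of Theorem \ref{thm:full}}
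Constants may again depend on $v_0$ and the law of $\X$, and we may assume that $n$ is large. Set
\[
\e_0=(1/2-\chi)/100,\qquad T=\lfloor n^{0.1}\rfloor,\qquad k=\lceil n^{0.3}\rceil.
\]
For an admissible $b$, let $z_1=(2y,Tb)$ with $|2y|\le\frac{1+v_0}2Tb$, and let $z_2=z_1+(0,2Tk)$.

\medskip\noindent\emph{Removing the jumps.}
Decomposing paths at the slab boundaries gives
\begin{equation}\label{eq:tr1}
\wh G(0,z_1)\le SA(y,T)+T\log(b+1).
\end{equation}
For the other direction, compare the optimal chain with a chain that has no jumps. This shows that the squares of its jumps sum to at most $2Tb(\kappa+1)/S\le k^2$. Insert $2k$ fresh rows before each slab, and realize each jump by a lattice path in those rows. This gives a coupling in which
\begin{equation}\label{eq:tr2}
\wh G(0,z_2)\ge SA(y,T)-2Tk\kappa.
\end{equation}
Both error terms are $O(n^{0.41})$.

\medskip\noindent\emph{Comparing the shapes.}
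Rounding and clipping lower a weight $\omega$ by at most $1/n+(\omega-\kappa)_+$. Apply \eqref{eq:tr1} to large multiples of $z_1$, with the same $b$, and use \ref{Martin}. This gives $\gamma(z_1)\le S\Gamma(y,T)+O(n^{0.41})$. Conversely, $\E\wh G(0,z_2)\le\gamma(z_2)+C$. Taking means in \eqref{eq:tr2} and using Theorem \ref{thm:aux} gives $S\Gamma(y,T)\le\gamma(z_2)+S\sigma_T+O(n^{0.41})$. Since $\gamma$ is Lipschitz and $S\ge n^{0.45}$,
\[
|S\Gamma(y,T)-\gamma(z_1)|\le2S\sigma_T.
\]

\medskip\noindent\emph{Conclusion.}
By Theorem \ref{thm:aux}, $|R(y,T)|\le\kappa\sigma_T$ except with probability $2e^{-\kappa}$. Also,
\[
\kappa S\sigma_T\le Cn^{0.45+0.1\chi+3\e_0}=Cn^{1/2-7\e_0}.
\]
Except with probability $Ce^{-c\kappa}$, no weight within distance $4n$ of the origin is clipped, and then $G^\full$ and $\wh G$ differ by $O(1)$ on the relevant paths. So each of the bounds
\[
G^\full(0,z_1)\le\gamma(z_1)+Cn^{1/2-7\e_0},\qquad G^\full(0,z_2)\ge\gamma(z_2)-Cn^{1/2-7\e_0}
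\]
fails with probability at most $Ce^{-c\kappa}$.

Given $z=(x,n)$, take $2y\in\{x,x+1\}$. For the upper tail, use the smallest even $b$ with $Tb\ge n+1$, and join $z$ to $z_1$. For the lower tail, use the largest even $b$ with $Tb+2Tk\le n-1$, and join $z_2$ to $z$. Each joining path has $O(T)$ steps, so its energy is $O(T\kappa)$ when no weight is clipped. Superadditivity gives the tail bound. The moment bounds follow, using Lemma \ref{lem:conc} on the exceptional event. \qed

\section{The unbound phase}\label{sec:unbound}

Put $\gamma_0=\gamma(0,1)$, $\delta(v)=\gamma_0-\gamma(v,1)$, and $E=n^{1/2-\e_0}$. The function $\delta$ is even and convex, and $\delta(0)=0$. Couple the two environments so that they agree on $\{x>0\}$.

\subsection{Excursions are nearly optimal}
\begin{proposition}\label{prop:exc}
$\P\bigl(G_n^\exc<\gamma_0n-CE\log^2n\bigr)\le Cn^{-10}$.
\end{proposition}

\begin{proof}
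There are two paths $(0,0)\to(0,2)$ and $\X$ is not constant, so $\gamma_0>\E\X$. On the other hand, for small $\lambda>0$, summing $e^{\lambda H(\pi)}$ over paths gives
\[
\gamma(v,1)\le\lambda^{-1}\bigl[\log\E e^{\lambda\X}+\mathrm{Ent}(\tfrac{1+v}2)\bigr],
\]
where $\mathrm{Ent}$ is the binary entropy. Hence $\limsup_{v\uparrow1}\gamma(v,1)\le\E\X$, and we can fix $v_0\in[1/2,1)$ with $\delta(v_0)>0$.

With probability at least $1-Cn^{-10}$, all weights in $[-2n,2n]\times[0,n]$, in both environments, are at most $\log^2n$ in absolute value, and the following holds. For all lattice points $u,u'\in[0,n]^2$ with $u'-u=(x,t)$ and $|x|\le t$,
\begin{align*}
|G^\full(u,u')-\gamma(x,t)|&\le E&&\text{if }|x|\le v_0t,\\
G^\full(u,u')&\le(\gamma_0-\delta(v_0)/2)t+E&&\text{if }|x|>v_0t.
\end{align*}
For $t\le n^{1/4}$ this follows from the bound on the weights. For larger $t$ it follows from Theorem \ref{thm:full} and Lemma \ref{lem:conc}. We work on this event. If $0<r\le v_0$ and $h=\delta(r)/r$, then convexity of $\delta$ gives, in both cases,
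\begin{equation}\label{eq:pen}
G^\full(u,u')\le\gamma_0t+E-\tfrac h4(|x|-rt).
\end{equation}

For $D\ge D_0:=\lceil32Ev_0/\delta(v_0)\rceil$, let $r_D$ be the smallest $r\in[1/n,v_0]$ with $\delta(r)/r\ge32E/D$. Put $h_D=\delta(r_D)/r_D$ and $t_D=\lfloor D/(10r_D)\rfloor$.

Suppose that $u,u'$ are both at distance at least $D$ from the wall, that $t\le t_D$, and that $|x|\le r_Dt$. Then $G^\full(u,u')\ge\gamma_0t-h_Dr_Dt-E$. By two uses of \eqref{eq:pen}, the free energy of the paths through a given site of the wall is smaller than this by at least
\[
\tfrac12h_DD-\tfrac54h_Dr_Dt-3E\ge\tfrac38h_DD-3E\ge9E.
\]
There are at most $n$ such sites. Therefore
\begin{equation}\label{eq:seg}
\text{the paths $u\to u'$ that avoid $\V$ have free energy at least }\gamma(x,t)-E-1.
\end{equation}

We now build the excursion, measuring its cost relative to $\gamma_0$ per unit time. First go diagonally to $(D_0,D_0)$, at cost $O(E\log^2n)$.

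Suppose the current distance from the wall is $D$ and that $t_D\le n/\log^2n$. Then $r_D>1/n$, so $h_D=32E/D$ by continuity. Advance by $(x,t_D)$, where $x$ is the largest integer of the correct parity with $x\le r_Dt_D$. Then $D/20\le x\le D/10$. By \eqref{eq:seg}, this move costs at most $h_Dr_Dt_D+E+1\le5E$.

The distance grows geometrically and $t_D\ge D/10-1$. So after $O(\log n)$ moves, taking total time $o(n)$, we reach a distance $D$ with $t_D>n/\log^2n$. Use the mirror image of these moves to arrive at $(0,n)$. Bridge the remaining gap with $O(\log^2n)$ vertical moves of even duration at most $t_D$. Each costs at most $E+1$ by \eqref{eq:seg}. The total cost is $O(E\log^2n)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}(ii): fluctuations}
Suppose $g=g^\bk$. Then $g\le\gamma_0$, and $G_n\ge G_n^\exc$. Proposition \ref{prop:exc} gives $\E(gn-G_n)_+\le CE\log^2n$, where the exceptional event is handled by Lemma \ref{lem:conc}. Since $\E G_n\le gn$, it follows that
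\[
\|G_n-gn\|_1\le Cn^{1/2-\e_0}\log^2n.
\]
By Lemma \ref{lem:conc}, we then also have $\|G_n-gn\|_4\le C\sqrt n\log^2n$. H\"older's inequality yields
\begin{equation}\label{eq:final}
\E(G_n-gn)^2\le\|G_n-gn\|_1^{2/3}\,\|G_n-gn\|_4^{4/3}\le Cn^{1-\e_0/2}.
\end{equation}
This proves \eqref{eq:sub}.

\subsection{Proof of Theorem \ref{thm:main}(ii): depinning}
We use a variance lower bound of Newman--Piza type \cite{NP95}. Fix $x_0$ with $\P(\X>x_0)\le1/8$. Call a site $u$ \emph{low} if it lies on an odd row and $\omega(u)\le x_0$. Sites on odd rows are not on the wall. For such a site, put
\[
p_u=\E\bigl[\Q(u\in\pi)\mathbf 1_{\{\omega(u)\le x_0\}}\bigr],\qquad f_u(x)=\E[G_n\,|\,\omega(u)=x].
\]
The function $f_u$ is convex and nondecreasing on $\R$. Its right derivative satisfies $f_u'(x)\ge\E[\Q(u\in\pi)\,|\,\omega(u)=x]$. Hence $f_u'(x_0)\ge p_u$.

We claim that $\Var f_u(\X)\ge cp_u^2$. If $\X$ is unbounded above, compare the events $\{\X\le x_0\}$ and $\{\X\ge x_0+1\}$. If $G=F$, then $f_u'(x)\ge e^{-|x-x_0|}f_u'(x_0)$, and we compare the events $\{\X\in I_\pm\}$ from Section \ref{sec:pos}. By \eqref{eq:bessel} and \eqref{eq:final},
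\[
\sum_up_u^2\le Cn^{1-\e_0/2}.
\]

Let $k=\lceil10\log n\rceil$ and $W=n^{\e_0/4}$. Except with probability $Cn^24^k8^{-k}\le Cn^{-2}$, every path of $2k$ steps starting in $[0,n]^2$ visits a low site. On this event, if $\pi(t)\le W$ and $t\le n-2k$, then $\pi$ visits a low site in the strip $\{x\le W+2k\}$ during $(t,t+2k]$. By Cauchy--Schwarz,
\begin{align*}
\sum_{t=0}^n\E\,\Q(\pi(t)\le W)&\le Ck\Bigl(1+\sum_{u\text{ in the strip}}p_u\Bigr)\\
&\le Ck\bigl(nW\cdot n^{1-\e_0/2}\bigr)^{1/2}\le Cn^{1-\e_0/8}\log n.
\end{align*}
Thus \eqref{eq:sub} and \eqref{eq:depin} both hold with $\e=\e_0/10$. \qed

\begin{thebibliography}{BBCS18}
\footnotesize
\bibitem[Ale97]{Ale97} K.~S. Alexander, Approximation of subadditive functions and convergence rates in limiting-shape results, \emph{Ann. Probab.} 25 (1997).
\bibitem[AZ13]{AZ13} K.~S. Alexander and N. Zygouras, Subgaussian concentration and rates of convergence in directed polymers, \emph{Electron. J. Probab.} 18 (2013).
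\bibitem[AW99]{AW99} S.~E. Alm and J.~C. Wierman, Inequalities for means of restricted first-passage times in percolation theory, \emph{Combin. Probab. Comput.} 8 (1999).
\bibitem[AB26]{AB26} S. Armstrong and A. Bou-Rabee, Fluctuation bounds for rotationally invariant first-passage percolation, arXiv:2610.42124.
\bibitem[BBCS18]{BBCS18} J. Baik, G. Barraquand, I. Corwin and T. Suidan, Pfaffian Schur processes and last passage percolation in a half-quadrant, \emph{Ann. Probab.} 46 (2018).
\bibitem[BR01]{BR01} J. Baik and E.~M. Rains, The asymptotics of monotone subsequences of involutions, \emph{Duke Math. J.} 109 (2001).
\bibitem[BCD23]{BCD23} G. Barraquand, I. Corwin and S. Das, KPZ exponents for the half-space log-gamma polymer, arXiv:2310.10019.
\bibitem[BW23]{BW23} G. Barraquand and S. Wang, An identity in distribution between full-space and half-space log-gamma polymers, \emph{Int. Math. Res. Not.} (2023).
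\bibitem[BSS26]{BSS26} R. Basu, V. Sidoravicius and A. Sly, Rotationally invariant first passage percolation: Breaking the $n/\log n$ variance barrier, arXiv:2604.01214.
\bibitem[BR08]{BR08} M. Bena\"im and R. Rossignol, Exponential concentration for first passage percolation through modified Poincar\'e inequalities, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 44 (2008).
\bibitem[BKS03]{BKS03} I. Benjamini, G. Kalai and O. Schramm, First passage percolation has sublinear distance variance, \emph{Ann. Probab.} 31 (2003).
\bibitem[BK85]{BK85} J. van den Berg and H. Kesten, Inequalities with applications to percolation and reliability, \emph{J. Appl. Probab.} 22 (1985).
\bibitem[Bil68]{Bil68} P. Billingsley, \emph{Convergence of Probability Measures}, Wiley, 1968.
\bibitem[CV06]{CV06} F. Comets and V. Vargas, Majorizing multiplicative cascades for directed polymers in random media, \emph{ALEA} 2 (2006).
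\bibitem[DHS15]{DHS15} M. Damron, J. Hanson and P. Sosoe, Sublinear variance in first-passage percolation for general distributions, \emph{Probab. Theory Related Fields} 163 (2015).
\bibitem[DZ24]{DZ24} S. Das and W. Zhu, The half-space log-gamma polymer in the bound phase, arXiv:2310.10960.
\bibitem[DEP25]{DEP25} B. Dembin, D. Elboim and R. Peled, On the influence of edges in first-passage percolation on $\Z^d$, \emph{Ann. Probab.} (2025).
\bibitem[Gin23]{Gin23} V. Ginsburg, Pinning, diffusive fluctuations, and Gaussian limits for half-space directed polymer models, arXiv:2312.11439.
\bibitem[Gra12]{Gra12} B.~T. Graham, Sublinear variance for directed last-passage percolation, \emph{J. Theoret. Probab.} 25 (2012).
\bibitem[IMS22]{IMS22} T. Imamura, M. Mucciconi and T. Sasamoto, Solvable models in the KPZ class: approach through periodic and free boundary Schur measures, arXiv:2204.08420.
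\bibitem[Kar85]{Kar85} M. Kardar, Depinning by quenched randomness, \emph{Phys. Rev. Lett.} 55 (1985).
\bibitem[Kes93]{Kes93} H. Kesten, On the speed of convergence in first-passage percolation, \emph{Ann. Appl. Probab.} 3 (1993).
\bibitem[Mar02]{Mar02} J.~B. Martin, Linear growth for greedy lattice animals, \emph{Stochastic Process. Appl.} 98 (2002).
\bibitem[NP95]{NP95} C.~M. Newman and M.~S.~T. Piza, Divergence of shape fluctuations in two dimensions, \emph{Ann. Probab.} 23 (1995).
\bibitem[Rei00]{Rei00} D. Reimer, Proof of the van den Berg--Kesten conjecture, \emph{Combin. Probab. Comput.} 9 (2000).
\end{thebibliography}

\end{document}
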